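\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}

\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fv}{\mathfrak{v}}

\begin{document}

\title[Positively curved steady K\"ahler-Ricci solitons]{Torus symmetry and asymptotic cones of positively curved steady K\"ahler-Ricci solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every steady K\"ahler-Ricci soliton with nonnegative bisectional curvature and positive Ricci curvature is asymptotic to a Euclidean simplicial cone with no obtuse dihedral angle, and admits an isometric torus action whose rank is at least the dimension of this cone. Nothing is assumed about dimension, symmetry, volume or curvature decay. In particular, either the curvature tends to zero at infinity or the soliton has a two-torus of isometries.
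\end{abstract}

\maketitle

\section{Introduction}

In \cite{DZ3}, improving their result in \cite{DZ2}, Deng and Zhu prove

\begin{theo}\label{thm-old}
A steady K\"ahler-Ricci soliton with nonnegative bisectional curvature and positive Ricci curvature is never $\kappa$-noncollapsed.
\end{theo}

Behind this theorem lies the problem of describing all such solitons. Cao \cite{C1} constructed a $U(n)$-invariant one and conjectured that it is the only positively curved example. Others were found by Apostolov-Cifarelli \cite{AC} and Chan-Conlon-Lai \cite{CCL}. In this paper we determine the geometry at infinity of every soliton in the class, and we show that it forces symmetry.

Throughout, $(M,g,f)$ is a complete steady gradient K\"ahler-Ricci soliton of complex dimension $n$ with nonnegative bisectional curvature and positive Ricci curvature. By Cao's dimension reduction \cite{C2}, the last condition only removes a flat factor from the universal cover. By \cite{DZ1}, $f$ has a unique critical point $o$. By Bryant \cite{Bry} (see also \cite{CT}), there are global holomorphic coordinates $z:M\to\mathbb C^n$, called Poincar\'e coordinates, in which
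\[
Z:=g^{i\bar j}f_{\bar j}\,\partial_i=\sum_{i=1}^n h_iz_i\partial_i .
\]
Here $h_1,\dots,h_n>0$ are the Ricci eigenvalues at $o$. Let $\Phi_\tau(z)=(e^{h_i\tau/2}z_i)$ be the flow of $\re Z$, and put $g_\tau=\Phi_\tau^*g$.

\begin{theo}\label{thm-symmetry}
There are Poincar\'e coordinates, a partition $\{1,\dots,n\}=I_1\sqcup\dots\sqcup I_k$ into nonempty blocks, and a positive definite real symmetric $k\times k$ matrix $A$ with the following properties. Write
\[
Z_a=\sum_{i\in I_a}h_iz_i\partial_i,\qquad \ell_a=\sum_{i\in I_a}h_i,\qquad (A^{ab})=A^{-1}.
\]

i) Each $\im Z_a$ is a Killing field of $g$.

ii) As $\tau\to\infty$, locally uniformly on $M$,
\[
g_\tau^{-1}\longrightarrow\sum_{a,b}A^{ab}Z_a\otimes\bar Z_b .
\]

iii) $A_{ab}\le0$ for $a\ne b$, and $\sum_bA_{ab}=\ell_a$.

iv) For $p\in M$, let $J=\{a:Z_a(p)=0\}$ and let $A_J$ be the corresponding principal submatrix. Then
\[
\lim_{\tau\to\infty}R(\Phi_\tau p)=\sum_{a,b\in J}(A_J^{-1})_{ab}\,\ell_a\ell_b .
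\]
In particular, this limit vanishes if and only if $J$ is empty.
\end{theo}

Let $\mu=(\mu_1,\dots,\mu_k)$ be the moment map, defined by $\nabla^{1,0}\mu_a=Z_a$ and $\mu(o)=0$. Let $P$ be the orthant $[0,\infty)^k$ with the flat metric $\frac12\sum A^{ab}dm_adm_b$.

\begin{theo}\label{thm-cone}
The map $\mu:M\to P$ is $1$-Lipschitz, and
\[
d(x,y)=d_P(\mu(x),\mu(y))+o(r)\quad\text{uniformly for }x,y\in B(o,r).
\]
The spaces $(M,r^{-2}g,o)$ converge to $(P,0)$ in the pointed Gromov-Hausdorff sense as $r\to\infty$. Thus the asymptotic cone of $M$ is a $k$-dimensional simplicial cone whose dihedral angles are at most $\pi/2$.
\end{theo}

The two theorems have the following consequences.

\begin{cor}\label{cor-main}
i) $M$ has an isometric torus of rank at least the dimension $k$ of its asymptotic cone. It is toric if the $h_i$ within each block are rationally independent.

ii) $R\to0$ at infinity if and only if the asymptotic cone is a ray. Otherwise $M$ has a two-torus of isometries.

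iii) If $M$ is not a Riemannian product, then the matrix $A$ is irreducible. In particular, if $M$ has positive bisectional curvature and $k=2$, then it is asymptotic to a sector of angle strictly less than $\pi/2$.
\end{cor}

A main step in \cite{DZ2,DZ3} is to prove $R(\Phi_\tau p)\to0$ under the noncollapsing assumption. Without that assumption, Theorem \ref{thm-symmetry} says exactly where this decay fails, namely at the zeros of the Killing fields $\im Z_a$.

The new ingredient is an analysis of the decreasing limit $G_\infty$ of the inverse metrics $g_\tau^{-1}$, which may have any rank. We first show that, off an analytic set, $G_\infty$ is a sum of squares of multivalued holomorphic vector fields. We then rule out monodromy, and obtain the Killing property from a parabolic identity of Matsushima type. In complex dimension one, the backward limit of the inverse metric was used by Daskalopoulos-Hamilton-Sesum \cite{DHS}. The function $w$ in Section 2 is a steady form of Perelman's Ricci potential (cf. \cite{JST}), and we use conjugate heat kernels in the manner of Bamler \cite{Ba}.

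Our results are a K\"ahler counterpart, in all dimensions, of Lai's theorem \cite{L1} that a positively curved steady soliton of real dimension three is $O(2)$-symmetric and asymptotic to a ray or a sector. There every angle in $(0,\pi)$ occurs \cite{L2}. For complex surfaces with proper potential and $R\to0$, the isometry group was recently determined by Tran \cite{Tr}.

We do not obtain a full classification. We expect every soliton in our class to be toric, but we do not prove the additional symmetry inside a block whose $h_i$ are rationally dependent. Nor do we address existence or uniqueness for given $h$ and $A$.

\section{Primary results}

We write $\Delta=g^{i\bar j}\partial_i\partial_{\bar j}$, $R=g^{i\bar j}R_{i\bar j}$ and $R_{i\bar j}=f_{i\bar j}$, with $f(o)=0$. Distances are measured by $2\re(g_{i\bar j}dz^i\otimes d\bar z^j)$. With $\lambda=\sum h_i$, the soliton identities are
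\begin{equation}\label{soliton}
R+|Z|^2=\lambda,\qquad \partial R=-\Ric(\cdot,\bar Z).
\end{equation}
Since $|\Rm|\le C_nR$, the curvature is bounded, and so are its derivatives \cite{Sh}. Along $\Phi_\tau$ the function $f$ grows at the increasing rate $|Z|^2$. Hence $f$, $d(o,\cdot)$ and $\log|z|$ are comparable outside a compact set. Also $Z(f+\log\det g)=|Z|^2+R-\lambda=0$, so $\det g=ce^{-f}$.

We have $\partial_\tau g_\tau=\Ric_\tau$, the Ricci tensor of $g_\tau$. Thus $\tau$ is backward time for the K\"ahler-Ricci flow on the fixed manifold $\mathbb C^n$. Norms and derivatives at time $\tau$ refer to $g_\tau$, and $dV_E$ is Lebesgue measure.

Let $G_\tau=g_\tau^{-1}$, a Hermitian form on $T^*M$. By the curvature assumption, $\log|\Xi|^2_{g_\tau}$ is plurisubharmonic (psh) for every local holomorphic $(p,0)$-form $\Xi$, and $G_\tau$ is a psh function on $T^*M$. Consequently, for a covector $\xi$, the function $\zeta\mapsto\log|(e^{-\zeta Z})^*\xi|_g^2$ is subharmonic. It is independent of $\im\zeta$, because $\im Z$ is Killing. So $G_\tau(\xi)$ is convex in $\tau$. It decreases to a limit $G_\infty(\xi)$, which is again psh on $T^*M$. If $\Ric^\sharp_\tau=-\partial_\tau G_\tau$ denotes the Ricci tensor with raised indices, convexity gives
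\begin{equation}\label{convex}
0\le\tau\Ric^\sharp_\tau\le2(G_{\tau/2}-G_\tau)\longrightarrow0\quad\text{pointwise}.
\end{equation}
For a vector $v$ put $|v|_\infty=\lim|v|_{g_\tau}\in[0,\infty]$. Then $|v|_\infty\le1$ if and only if $v\otimes\bar v\le G_\infty$.

Set $R_s=R\circ\Phi_s$ and
\[
\phi=\int_{-\infty}^0f\circ\Phi_s\,ds,\qquad \rho_\tau=f-\int_0^\tau R_s\,ds,\qquad \phi_\tau=\phi+\int_0^\tau\rho_s\,ds .
\]
Then $\rho_\tau=f\circ\Phi_\tau-\lambda\tau$ and $\phi_\tau=\phi\circ\Phi_\tau-\lambda\tau^2/2$. Moreover
\[
\partial\bar\partial\phi_\tau=g_\tau,\qquad \partial\bar\partial\rho_\tau=\Ric_\tau,\qquad \det g_\tau=ce^{-\rho_\tau},\qquad \phi\ge f^2/2\lambda .
\]
For $\tau\ge0$ we have $\rho_\tau\le f\le C\log(2+|z|)$. So for every affine complex line $L$ and compact set $\mathcal K$, the Ricci and K\"ahler forms satisfy
\begin{equation}\label{area}
\int_L\Ric_\tau\le C,\qquad \int_{L\cap\mathcal K}\omega_\tau+\int_{\mathcal K}\tr_gg_\tau\,dV_E\le C_{\mathcal K}(1+\tau).
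\end{equation}

Let $\cL=\partial_\tau+\Delta_{g_\tau}$. We call a function caloric if $\cL$ annihilates it.

\begin{lem}\label{lem-w}
The function $w=w_\tau=\phi_\tau-\tau\rho_\tau=\phi+\int_0^\tau sR_s\,ds$ satisfies
\[
\partial\bar\partial w=g_\tau-\tau\Ric_\tau,\qquad \cL w=n,\qquad |\partial w|^2+\tau^2R_\tau\le2w .
\]
\end{lem}

\begin{proof}
The two identities are immediate. Integration by parts gives $\phi=\int_{-\infty}^0s(R_s-\lambda)\,ds$. So by (\ref{soliton}), for any $(1,0)$-vector $v$,
\[
\partial w(v)=-\int_{-\infty}^\tau s\Ric_s(v,\bar Z)\,ds,\qquad
\int_{-\infty}^\tau s^2\Ric_s(Z,\bar Z)\,ds=2w-\tau^2R_\tau .
\]
Since $\int_{-\infty}^\tau\Ric_s(v,\bar v)\,ds=|v|^2_{g_\tau}$, the Cauchy-Schwarz inequality finishes the proof.
\end{proof}

For $0\le s<\tau$ let $\nu_{x,s;\tau}$ be the conjugate heat kernel measure based at $(x,s)$, and put $\nu_{x;\tau}=\nu_{x,0;\tau}$. The curvature is bounded, so the kernel has Gaussian decay. Hence $\frac d{d\tau}\int q\,d\nu=\int\cL q\,d\nu$ whenever $q$ and its derivatives grow at most exponentially. This covers all the smooth functions used below.

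If $\psi$ is caloric and $V$ is a holomorphic vector field, then
\begin{equation}\label{bochner}
\begin{gathered}
\cL|\partial\psi|^2=|\nabla\nabla\psi|^2+|\nabla\bar\nabla\psi|^2,\qquad \cL|V|^2=|\nabla V|^2,\\
\cL(V\psi)=g^{j\bar l}\,\nabla_jV^i\,\psi_{i\bar l}.
\end{gathered}
\end{equation}
For real caloric $\psi$ we also have $\cL\psi^2=2|\partial\psi|^2$, and therefore
\begin{equation}\label{gradient}
2(\tau-s)|\partial\psi|^2(x,s)\le\int\psi^2\,d\nu_{x,s;\tau}.
\end{equation}

Suppose that $q$ is bounded on $M\times[0,\infty)$ and $\cL q\ge0$. The caloric functions $\int q\,d\nu_{x,s;\tau}\ge q(x,s)$ increase with $\tau$, and their gradients tend to zero by (\ref{gradient}). Hence
\begin{equation}\label{liouville}
\lim_{\tau\to\infty}\int q\,d\nu_{x;\tau}=\sup q,\quad\text{locally uniformly in }x.
\end{equation}

By a \emph{bounded solution} we mean a tensor $U$ with $\|U\|:=\sup_{M\times[0,\infty)}|U|<\infty$ which is either a time-independent holomorphic vector field, or $\partial\psi$ for a complex-valued caloric function $\psi$. In both cases $\cL|U|^2=|\nabla U|^2$, so
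\begin{equation}\label{energy}
\|U\|^2=\lim_{\tau\to\infty}\int|U|^2d\nu_{x;\tau},\qquad \int_0^\infty\!\!\int|\nabla U|^2d\nu_{x;\tau}\,d\tau\le\|U\|^2 .
\end{equation}

The next lemma shows that most points stay near the center of the heat kernel at suitable times. For $\tau\ge1$ put
\[
\Lambda_\tau(x)=\sqrt\tau+\sqrt{w_\tau(x)}+\int_1^\tau\sqrt{w_s(x)}\,\frac{ds}s .
\]

\begin{lem}\label{lem-scales}
i) For all $x,y\in M$ and $\tau\ge1$,
\[
\int d_\tau(x,\cdot)\,d\nu_{x;\tau}\le C\min\{\Lambda_\tau(x),\tau\},\qquad d_\tau(x,y)\le C\big(d_0(x,y)+\Lambda_\tau(x)+\Lambda_\tau(y)\big).
\]

ii) Let $\mathcal K$ be compact, $b>0$ and $T\ge4$. Let $m\le T^b\,dV_E$ be a probability measure on $\mathcal K$. Then there is $\tau\in[\sqrt T,T]$ with $\int\Lambda_\tau\,dm\le C(\mathcal K,b)\sqrt\tau$.
\end{lem}

\begin{proof}
i) Let $\kappa=\sqrt{w_s(x)+s}/s$. By Lemma \ref{lem-w}, $\sqrt w$ is uniformly Lipschitz, and $|\Rm|\le C\kappa^2$ on $B_s(x,1/\kappa)$. We use Perelman's estimate \cite[Lemma 8.3(a)]{Pe} outside this ball and Laplacian comparison inside it. This gives
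\[
\cL\sqrt{d_s^2(x,\cdot)+s}\le C\kappa
\]
in the barrier sense. As the curvature is bounded, $\kappa$ may also be replaced by $1+s^{-1/2}$. Integration gives the first inequality. The second follows in the same way from \cite[Lemma 8.3(b)]{Pe}.

ii) The set $\Phi_T\mathcal K$ lies in a ball of radius $CT$. So $\int_{\mathcal K}e^{-\rho_T}dV_E\le CT^{2n}$ by volume comparison. Jensen's inequality then gives $\int\!\int_0^TR_s\,ds\,dm\le C\log T$. Since
\[
\int_1^Tw_ss^{-2}\,ds\le w_1+\int_1^TR_s\,ds,
\]
the Cauchy-Schwarz inequality yields $\int\!\int_1^T\sqrt{w_s/s}\,\frac{ds}s\,dm\le C\log T$. By Fubini's theorem,
\[
\int_1^T\Big(\int\tau^{-1/2}\Lambda_\tau\,dm\Big)\frac{d\tau}\tau\le C\log T,
\]
and the claim follows.
\end{proof}

We call a sequence $(x_i,\tau_i)$ \emph{central} if the $x_i$ lie in a compact set, $\tau_i\to\infty$, and $\Lambda_{\tau_i}(x_i)\le C\sqrt{\tau_i}$. By Lemma \ref{lem-scales}, every ball contains a central sequence.

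\begin{lem}\label{lem-central}
Let $(x_i,\tau_i)$ be central, let $K<\infty$, and put $B_i=B_{\tau_i}(x_i,K\sqrt{\tau_i})$. The following hold uniformly on $B_i$ at time $\tau_i$.

i) Along a subsequence, there are $c>0$ and $\Ric$-invariant subbundles $N_i\subset T^{1,0}M|_{B_i}$ of a fixed rank, such that $\Ric\ge c/\tau_i$ on $N_i^\perp$. The second fundamental form of $N_i$ is $o(\tau_i^{-1/2})$, and the curvature of its induced connection is $o(\tau_i^{-1})$.

ii) For every bounded solution $U$, we have $|U|\to\|U\|$ and $|\nabla^mU|=o(\tau_i^{-m/2})$ for $m\ge1$.
\end{lem}

\begin{proof}
On the ball of radius $(K+1)\sqrt{\tau_i}$ we have $w_{\tau_i}\le C\tau_i$, so $|\Rm|\le C/\tau_i$. This bound persists for $\tau\ge\tau_i$, because $R_\tau$ decreases. Lift to tangent spaces by the exponential map, and use Shi's estimates and the holomorphic coordinates of \cite{TY}. We find that each point of $B_i$ is the center of a \emph{chart}. By this we mean a holomorphic immersion of the unit ball of $\mathbb C^n$ under which the flows $\tau_i^{-1}g_{s\tau_i}$, $1\le s\le2$, are uniformly equivalent to the Euclidean metric and bounded in every $C^m$. By volume comparison, a bounded number of small concentric balls in such charts cover $B_i$. Along a subsequence, the flows converge smoothly in each of these charts.

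i) In a limit flow, $(\partial_t-\Delta)\Ric\ge0$ in an evolving unitary frame, where $t=-s$. By Hamilton's strong maximum principle \cite{Ha}, the kernel of $\Ric$ at $s=1$ has constant rank and is parallel. It is flat, since the bisectional curvature is nonnegative. The rank is the same in overlapping charts. Let $N_i$ be spanned by the eigenvectors of $\Ric$ whose rescaled eigenvalues tend to zero.

ii) By (\ref{liouville}) and Lemma \ref{lem-scales}, there are points $y_i$ within distance $C\sqrt{\tau_i}$ of $x_i$ at which $|U|\to\|U\|$. Enlarging $K$, we may assume $y_i\in B_i$. In the chart at $y_i$, the rescaled $U$ subconverges smoothly. The limit of $|U|^2$ is a subsolution which attains its maximum at the final time. So it is constant, and the limit of $U$ is parallel. We repeat this in neighboring charts and cover $B_i$ in a bounded number of steps.
\end{proof}

\section{Proof of Theorem \ref{thm-symmetry}}

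The key step is the following description of $G_\infty$.

\begin{prop}\label{prop-key}
There are holomorphic vector fields $V_1,\dots,V_k$ on $M$, pointwise independent on a dense open set, such that $G_\infty=\sum_aV_a\otimes\bar V_a$ everywhere on $M$.
\end{prop}

Fix a Euclidean ball $U_0$. By Lemma \ref{lem-scales}, we can choose $\tau_i\to\infty$ with $\int_{U_0}\Lambda_{\tau_i}dV_E\le C\sqrt{\tau_i}$. By (\ref{area}), we may assume that $\Ric_{\tau_i}$ converges to a closed positive current $\Theta$. For a small $\varepsilon=\varepsilon(n)>0$, let $E$ be the set where the Lelong number of $\Theta$ is at least $\varepsilon$. By Siu's theorem \cite{Si}, $E$ is a proper analytic subset of $M$.

\begin{lem}\label{lem-diameter}
Every compact subset of $M\setminus E$ has $g_{\tau_i}$-diameter $O(\sqrt{\tau_i})$.
\end{lem}

\begin{proof}
As $M\setminus E$ is connected, it suffices to treat a neighborhood of a point $x\notin E$. Choose $r>0$ so small that, for large $i$, the Euclidean ball of radius $2r$ about $x$ has $\Ric_{\tau_i}$-mass at most $C_n\varepsilon r^{2n-2}$. Let $|y-x|\le c_nr$, and consider the complex affine discs $D$ of radius $r$ centered at $y$. By Crofton's formula, if $\varepsilon$ is small, then at least $9/10$ of them satisfy $\int_D\Ric_{\tau_i}\le1$.

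Take such a disc, with coordinate $\zeta$, and put $v=\partial_\zeta$. Let $q\ge0$ be the Green potential of the measure $\Ric_{\tau_i}|_D$. By Jensen's inequality, $\|e^q\|_{L^4(D)}\le C$. The Gauss equation and the curvature assumption give
\[
-\partial_\zeta\partial_{\bar\zeta}\log|v|^2\le\Ric(v,\bar v).
\]
Thus $\log|v|-q$ is subharmonic. By (\ref{area}) and the mean value inequality, $|v|\le C\sqrt{\tau_i}\,e^q$ on $\frac34D$. So $|v|$ has $L^4$ norm $O(\sqrt{\tau_i})$ there. By Morrey's inequality, $d_{\tau_i}(y,\cdot)\le C\sqrt{\tau_i}$ on $\frac12D$.

These half discs fill $9/10$ of the Euclidean ball of radius $r/2$ about $y$. If $c_n$ is small, the sets so obtained from any two points $y$ intersect.
\end{proof}

\begin{lem}\label{lem-local}
There is an integer $k$ such that, near each point of $M\setminus E$, we have $G_\infty=\sum_{a=1}^kV_a\otimes\bar V_a$ for holomorphic vector fields $V_a$ that are pointwise independent on a dense open set. They are unique up to a constant unitary matrix.
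\end{lem}

\begin{proof}
Let $U\Subset M\setminus E$ be a Euclidean ball. By Lemma \ref{lem-diameter} and the choice of $\tau_i$, it lies in the balls $B_i$ about a central sequence, for some $K$. Let $N_i$ be given by Lemma \ref{lem-central}, and let $j$ be its rank.

Measure the form indices with the Euclidean metric and the bundle indices with $g_{\tau_i}$. By (\ref{area}), both the curvature and the second fundamental form of $N_i$ then tend to zero in $L^1(U)$. Construct a unitary frame $e^i_1,\dots,e^i_j$ of $N_i$ by parallel transport along straight segments from a point of $U$. Its connection form is the radial integral of the curvature. Averaging over the initial point, we can choose this point so that the connection form tends to zero in $L^1(U)$. Hence
\begin{equation}\label{frame}
\nabla e^i_a\to0\quad\text{in }L^1(U).
\end{equation}

Since $g\le g_{\tau_i}$, the Euclidean components of $e^i_a$ are bounded, and their $\bar\partial$-derivatives tend to zero in $L^1$. By the Bochner-Martinelli formula, a subsequence of $e^i_a$ converges almost everywhere to a holomorphic field $V_a$. By (\ref{convex}),
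\begin{equation}\label{remainder}
0\le G_{\tau_i}-\sum_ae^i_a\otimes\bar e^i_a\le c^{-1}\tau_i\Ric^\sharp_{\tau_i}\to0 .
\end{equation}
So $G_\infty=\sum_{a\le j}V_a\otimes\bar V_a$ almost everywhere. Both sides are psh on $T^*U$, so they agree everywhere. It follows that
\begin{equation}\label{dual}
|v|_\infty^2=\min\Big\{\sum|c_a|^2:\ v=\sum c_aV_a(x)\Big\},\qquad v\in T_x^{1,0}M .
\end{equation}

Next we show that the pointwise linear relations among the $V_a$ are constant. The functions $g_{\tau_i}(V_a,\bar e^i_b)$ are bounded. By (\ref{frame}), they subconverge almost everywhere to holomorphic functions $p_{ab}$, and $\sum_b|p_{ab}|^2\le|V_a|_\infty^2$. By (\ref{remainder}), $V_a=\sum_bp_{ab}V_b$. So $(p_{ab})_b$ is the minimizer in (\ref{dual}) for $v=V_a$. This means that, at almost every $x$, the matrix $p$ is the orthogonal projection onto the complement of $\{c:\sum c_aV_a(x)=0\}$. A holomorphic Hermitian matrix is constant. After a constant unitary change, some of the $V_a$ therefore vanish identically and the others are independent almost everywhere.

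Their number is the generic rank of $G_\infty$, which is locally constant on the connected set $M\setminus E$. Two such frames differ by a holomorphic unitary matrix, and such a matrix is constant.
\end{proof}

The fields $V_a$ span a unitary local system on $M\setminus E$. Let $M^\circ\subset M\setminus E$ be the open set where they are independent. Let $\sigma(x,\tau)\in[0,1]$ be the product of the $k$ largest eigenvalues of $G_\infty$ relative to $G_\tau$. On $M\setminus E$ we have $\sigma=\det(g_\tau(V_a,\bar V_b))$. Hence $\sigma\le|V|^2$ for every $V=\sum c_aV_a$ with $|c|=1$. By (\ref{dual}) and Dini's theorem, $\sigma\to1$ locally uniformly on $M^\circ$.

\begin{lem}\label{lem-integrable}
Let $(x_i,\tau_i)$ be any central sequence with $\sigma(x_i,\tau_i)\to1$. For all $K,N<\infty$, along a subsequence,
\[
\int_{B_i}\sigma^{-N}\,dV_{g_{\tau_i}}\le C\tau_i^n .
\]
\end{lem}

\begin{proof}
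Let $y_i\in B_i$ satisfy $\sigma(y_i,\tau_i)\to1$, and pass to a limit flow in the chart at $y_i$. The $k$ top eigencovectors of $G_\infty$ at $y_i$ converge to orthonormal covectors $\xi_1,\dots,\xi_k$. Since $G_\infty\le G_{2\tau_i}\le G_{\tau_i}$, their norms in the limit flow are constant for $1\le s\le2$. So they lie in the kernel of $\Ric$, and they extend to parallel, hence holomorphic, $1$-forms on the chart.

With $G_\infty$ rescaled in the same way as the metrics, put
\[
v_i=\log\det\big(G_\infty(\xi_a,\bar\xi_b)\big).
\]
This is a decreasing limit of psh functions, so it is psh. We have $v_i\le\log\sigma+o(1)\le o(1)$ and $v_i(0)\to0$. Hence $v_i\to0$ in $L^1_{loc}$, and $\sigma\to1$ in measure on the chart.

By \cite[Theorem 4.4.5]{Ho}, psh functions $v<1$ on a ball which vanish at the center satisfy a uniform bound for $\int e^{-v}$ on the half ball. Apply this to $N(v_i-v_i(0))$. It bounds the integral of $\sigma^{-N}$ over the image of a smaller ball by $C\tau_i^n$. Since $\sigma\to1$ in measure, we can repeat the argument in neighboring charts. A bounded number of steps covers $B_i$.
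\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-key}]
Suppose that the local system has nontrivial monodromy around a component $D$ of $E$ of codimension one. Near a generic point of $D$, choose coordinates $(u,y)$ with $E=\{u=0\}$. The monodromy is unitary, so some unit combination of the $V_a$ has the form
\[
V=u^\alpha V',\qquad 0<\alpha<1,
\]
with $V'$ single-valued. Since $|V|_g\le1$, the field $V'$ is holomorphic across $D$.

\emph{Case 1: $V'u\neq0$ at some point of $D$.} Near this point we can choose $y$ so that $V'$ is a nowhere zero multiple of $\partial_u$. Then $|\partial_u|_{g_\tau}\le C|u|^{-\alpha}$ for all $\tau$. So nearby points are joined to $D$ by paths of bounded $g_\tau$-length. Take a central sequence in a small nearby ball $U\Subset M^\circ$. Then $B_i$ contains a point of $D$ for large $i$. But $\sigma\le|V|^2\le C_\tau|u|^{2\alpha}$, so $\sigma^{-N}$ is not integrable near that point if $N\ge1/\alpha$. This contradicts Lemma \ref{lem-integrable}.

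\emph{Case 2: $V'u=0$ on $D$.} Then $V=u^\alpha(b_0\,u\partial_u+\sum b_l\partial_{y_l})$ with bounded coefficients. Fix a small $r_0>0$ and a ball $U\Subset M^\circ$. For large $T$, put
\[
\delta=T^{-2/\alpha},\qquad S=\{\delta\le|u|\le2\delta,\ |y|\le r_0\}.
\]
For $\tau\le T$ we have $|\phi_\tau|\le CT^2$ on the coordinate neighborhood. Integrate $\partial\bar\partial\phi_\tau$ by parts in the coordinates $(\log u,y)$, in which $S$ has a fixed size. This shows that the mean of $|V|^2_{g_\tau}$ over $S$ is at most $C\delta^{2\alpha}T^2=CT^{-2}$.

Apply Lemma \ref{lem-scales} ii) to the average of the normalized Lebesgue measures of $U$ and $S$. We obtain $\tau\in[\sqrt T,T]$ and $x\in U$ with $\Lambda_\tau(x)\le C\sqrt\tau$. We also obtain a subset of $S$, of at least half the measure, on which
\[
\Lambda_\tau\le C\sqrt\tau,\qquad \sigma\le CT^{-2}.
\]
By Lemma \ref{lem-scales} i), this subset lies in $B_\tau(x,K\sqrt\tau)$ with $K$ independent of $T$. Its $g_\tau$-volume is at least $c\delta^2$, because $g_\tau\ge g$. So Lemma \ref{lem-integrable} gives $T^{2N-4/\alpha}\le CT^n$ along a sequence $T\to\infty$. This is false for large $N$.

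Thus the monodromy around each such $D$ is trivial. These loops normally generate $\pi_1(\mathbb C^n\setminus E)$, so the $V_a$ are single-valued. They are bounded and hence extend across $E$. The formula for $G_\infty$ holds on $E$ too, since both sides are psh.
\end{proof}

Now (\ref{dual}) holds at every point of $M$. By Dini's theorem, $G_\tau\to G_\infty$ locally uniformly.

Let $\fv$ be the space of holomorphic vector fields with $\|V\|<\infty$. It contains $Z$. By (\ref{dual}), every $V\in\fv$ is a combination of the $V_a$ with bounded holomorphic coefficients, and these are constant by Liouville's theorem. So $V_1,\dots,V_k$ is an orthonormal basis of $(\fv,\|\cdot\|)$. Write $\langle\cdot,\cdot\rangle$ for this inner product.

Since $\Phi_s$ preserves $G_\infty$, the fields $\Phi_s^*V$, $s\in\mathbb R$, are locally uniformly bounded. On the other hand, $\Phi_s$ multiplies each monomial vector field by a real exponential. Hence every $V\in\fv$ commutes with $Z$. In particular $V(o)=0$, and the Euclidean divergence of $V$ is a constant, which we denote by $\tr V$. The Riemannian divergence is
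\begin{equation}\label{div}
\dv V=\nabla_iV^i=\tr V-V\rho_\tau .
\end{equation}
By interior estimates, all covariant derivatives of $V$ are bounded.

\begin{prop}\label{prop-killing}
The space $\fv$ is an abelian Lie algebra. It is the complexification of the subspace $\fa$ of those $V\in\fv$ which are $(1,0)$-gradients of real functions. For $V\in\fa$, the field $\im V$ is Killing.
\end{prop}

\begin{proof}
For $V,V'\in\fv$, the bracket $\nabla_VV'-\nabla_{V'}V$ is a bounded solution. By Lemma \ref{lem-central} ii), its norm tends to zero along a central sequence, and hence it vanishes.

Let $V\in\fv$ with $\|V\|=1$. Define
\[
\theta=\theta_V=V\phi_\tau-\tau\tr V=Vw-\tau\dv V .
\]
Then $\nabla^{1,0}\theta=V$, and $\theta$ is caloric by (\ref{div}). By Lemma \ref{lem-w},
\[
\int|\theta|^2d\nu_{x;\tau}\le4\big(\phi(x)+n\tau\big)+2n\tau^2\int|\nabla V|^2d\nu_{x;\tau}.
\]
By (\ref{energy}), the last term is $o(\tau)$ along a sequence. So (\ref{gradient}) bounds $|\partial\theta|(x,0)$ independently of $x$. Since $\theta(\cdot,\tau)=\theta(\cdot,0)\circ\Phi_\tau-\tau\tr V$, it follows that $\partial\theta$ is a bounded solution.

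We claim that $\|\partial\theta\|\le1$. Take a central sequence $(x_i,\tau_i)$ and fix $r>0$. Consider the holomorphic discs
\[
\zeta\mapsto e^{\zeta V}x_i,\qquad |\zeta|\le r\sqrt{\tau_i}.
\]
They lie in $B_i$ for a suitable $K$. By Lemma \ref{lem-central} ii), $\tau_i\nabla\dv V=o(1)$ there. Since $\bar\partial\dv V=-\Ric(V,\cdot)$, also $\tau_i\Ric(V,\cdot)=o(1)$. Put $\eta=\partial w$, so that $|\eta|=O(\sqrt{\tau_i})$ on $B_i$. Then
\begin{align*}
\nabla_V\eta&=\partial\theta+\tau_i\,\partial\dv V-\eta(\nabla V)=\partial\theta+o(1),\\
\nabla_{\bar V}\eta&=(g_{\tau_i}-\tau_i\Ric)(\cdot,\bar V)=g_{\tau_i}(\cdot,\bar V)+o(1).
\end{align*}
Along each radius of the disc, $\partial\theta$ and $V$ are parallel up to $o(1)$. Their norms tend to $\|\partial\theta\|$ and $1$. Hence the mean of $|\eta|^2$ over the boundary circle is
\[
|\eta|^2(x_i)+r^2\tau_i\big(\|\partial\theta\|^2+1\big)+o(\tau_i).
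\]
Since $\partial_\zeta\partial_{\bar\zeta}w=1+o(1)$, the mean of $w$ is $w(x_i)+r^2\tau_i+o(\tau_i)$. The inequality $|\eta|^2\le2w$ now gives $\|\partial\theta\|^2\le1+Cr^{-2}$. Letting $r\to\infty$ proves the claim.

We have $|\nabla\bar\nabla\theta|=|\nabla V|$, so (\ref{bochner}) gives
\[
\cL\big(|\partial\theta|^2-|V|^2\big)=|\nabla\nabla\theta|^2 .
\]
Integrate against $\nu_{o;\tau}$, and use $V(o)=0$ and (\ref{energy}). We get
\[
\int_0^\infty\!\!\int|\nabla\nabla\theta|^2d\nu_{o;\tau}\,d\tau\le\|\partial\theta\|^2-1\le0 .
\]
So $\nabla\nabla\theta=0$, while $\bar\nabla\bar\nabla\theta=0$ because $V$ is holomorphic. Thus $\re\theta$ and $\im\theta$ have bounded holomorphic $(1,0)$-gradients at $\tau=0$. These gradients commute with $\im Z$, because $\theta$ and $g$ are invariant under it. Being holomorphic, they commute with $Z$, and so they lie in $\fv$. Finally, the imaginary part of a holomorphic gradient of a real function is Killing.
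\end{proof}

The fields $\im V$, $V\in\fa$, generate an abelian group of isometries fixing $o$. Its closure is a torus $\mathbb T$. Average the Poincar\'e coordinates over $\mathbb T$. The result intertwines $\Phi_s$ with its linear part and is a local chart at $o$, so it is again a global chart. Hence we may assume that
\[
V=\sum_i\alpha_i(V)\,z_i\partial_i,\qquad V\in\fa,
\]
with real linear forms $\alpha_i$ satisfying $\alpha_i(Z)=h_i$. The function $\phi$ is $\mathbb T$-invariant. So for $V\in\fa$ the function $\theta_V$ is real and invariant, and the inner product is real on $\fa$. Since $g_\tau(V,\bar Z)=V\rho_\tau$, equation (\ref{div}) and Lemma \ref{lem-central} ii) give
\begin{equation}\label{trace}
\langle V,Z\rangle=\tr V .
\end{equation}
Define $Y_i\in\fa$ by $\langle Y_i,V\rangle=\alpha_i(V)$ for all $V\in\fa$.

\begin{lem}\label{lem-psh}
The function $\theta_{Y_i}$ is psh. Equivalently, $\nabla Y_i\ge0$.
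\end{lem}

\begin{proof}
Fix $x_0$ with $z_i(x_0)\ne0$, and write $\nu_\tau=\nu_{x_0;\tau}$. Let $T$ be large. We have
\[
\log(1+|z|^2)\le C(1+\sqrt w),\qquad \int w\,d\nu_\tau=\phi(x_0)+n\tau .
\]
So for $\tau\le T$ the positive part of $\log|z_i|^2$ has $\nu_\tau$-integral $O(\sqrt T)$. By the mean value inequality, so does the negative part. Hence, for a fixed large $K$, we have $e^{K\sqrt T}|z_i|^2\ge1$ on a set of $\nu_\tau$-measure at least $1/2$. Put
\[
b=\log\big(1+e^{K\sqrt T}|z_i|^2\big),\qquad 0\le b\le C(\sqrt T+\sqrt w).
\]
Since $\cL b^2\ge2|\partial b|^2$, there is $\tau_T\in[T/2,T]$ with $\int|\partial b|^2d\nu_{\tau_T}\le C$. Moreover
\[
\int Vb\,d\nu_{\tau_T}=p_T\,\alpha_i(V)\quad\text{for all }V\in\fa,
\]
where $p_T\in[\frac14,1]$ does not depend on $V$.

Let $\psi_T$ be the caloric function on $M\times[0,\tau_T]$ which equals $b$ at time $\tau_T$. It is $\mathbb T$-invariant. Ni and Tam \cite{NT} proved that, along a K\"ahler-Ricci flow with bounded nonnegative bisectional curvature, the heat equation preserves plurisubharmonicity for smooth data of at most exponential growth together with their Laplacian. So $\psi_T$ is psh. By (\ref{gradient}), $|\partial\psi_T|^2\le C(1+w/T)$ for $\tau\le T/4$. By (\ref{bochner}),
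\[
\int_0^{\tau_T}\!\!\int|\nabla\bar\nabla\psi_T|^2d\nu_\tau\,d\tau\le C,
\]
and therefore
\[
\Big|\int V\psi_T\,d\nu_s-p_T\,\alpha_i(V)\Big|\le C\Big(\int_s^\infty\!\!\int|\nabla V|^2d\nu_\tau\,d\tau\Big)^{1/2}.
\]
After subtracting constants, a subsequence of $\psi_T$ converges to an invariant psh caloric function $\psi$ on $M\times[0,\infty)$. We have $\|\partial\psi\|<\infty$, and for some $p\ge\frac14$,
\begin{equation}\label{pairing}
\lim_{s\to\infty}\int V\psi\,d\nu_s=p\,\alpha_i(V),\qquad V\in\fa .
\end{equation}

By (\ref{energy}), $\|\partial\cdot\|^2$ is a quadratic form on real caloric functions with bounded gradient. We may take the orthonormal basis $V_a$ in $\fa$. The functions $\theta_{V_a}$ are then orthonormal for this form, and (\ref{pairing}) gives their inner products with $\psi$.

Since $|Z\psi|\le C$, the oscillation of the supremum of $\psi(\cdot,\tau)$ between any two fixed Euclidean balls about $o$ is bounded independently of $\tau$. As these functions are psh, their Euclidean gradients are bounded in $L^1$ on such a ball. By Lemma \ref{lem-scales}, we can therefore choose a central sequence along which the Euclidean norm of $\partial\psi$ is bounded. Along it, the locally uniform convergence of $G_\tau$ gives
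\[
|\partial\psi|^2=G_\infty(\partial\psi)+o(1)=\sum_a(V_a\psi)^2+o(1).
\]
Apply Lemma \ref{lem-central} ii) to $\partial\psi$ and to $\partial(\psi\pm\theta_{V_a})$. We obtain
\[
\|\partial\psi\|^2=\sum_a\big(p\,\alpha_i(V_a)\big)^2 .
\]
This is equality in Bessel's inequality, so $\|\partial(\psi-p\,\theta_{Y_i})\|=0$. Hence $\theta_{Y_i}$ is psh.
\end{proof}

Now we can finish the proof.

\begin{proof}[Proof of Theorem \ref{thm-symmetry}]
For $I\subset\{1,\dots,n\}$, let $\pi_I$ be the orthogonal projection of $\fa$ onto $\fa_I=\{Y_l:l\in I\}^\perp$. Take a point $p$ whose nonzero coordinates are those indexed by $I$. Then $\fa_I$ consists of the fields in $\fa$ which vanish at $p$. By (\ref{dual}),
\begin{equation}\label{limit-norm}
\lim_{\tau\to\infty}|V|_g^2(\Phi_\tau p)=\|V\|^2-\|\pi_IV\|^2,\qquad V\in\fa .
\end{equation}

Let $V'=Y_i-\pi_IY_i$. By (\ref{limit-norm}), the function $|V'|_g^2$ tends to its supremum along $\Phi_\tau p$. It has bounded derivatives, and it satisfies $(\Delta+\re Z)|V'|^2=|\nabla V'|^2$. Hence $\nabla V'\to0$ along this curve. The field $\pi_IY_i$ vanishes on the curve, so the eigenvalues of its covariant derivative there are the constants $\alpha_j(\pi_IY_i)$. By Lemma \ref{lem-psh} they are nonnegative. Thus
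\begin{equation}\label{schur}
\langle\pi_IY_i,\pi_IY_j\rangle\ge0\quad\text{for all }I,\ i,\ j .
\end{equation}

The $Y_i$ are nonzero and span $\fa$. Choose any basis among them, and let $I$ index all its members but one. Then $\fa_I$ is a line, and (\ref{schur}) says that every $Y_j$ has a nonnegative coefficient along the omitted member. So every such basis generates the same convex cone, and this cone contains all the $Y_j$. Each $Y_j$ belongs to some basis, so it lies on an edge of the cone.

Group the indices according to these $k$ edges, and call the groups $I_1,\dots,I_k$. Since $\langle Y_i,Z\rangle=h_i$, we have $Y_i=h_iW_a$ for $i\in I_a$, where $W_1,\dots,W_k$ is a basis of $\fa$. The dual basis has weights $h_i$ on $I_a$ and zero elsewhere, so it is $Z_1,\dots,Z_k$. This proves i).

Put $A_{ab}=\langle Z_a,Z_b\rangle$. Then ii) is Proposition \ref{prop-key}. By (\ref{trace}), $\sum_bA_{ab}=\langle Z_a,Z\rangle=\ell_a$. For $a\ne b$, let $I$ be the union of the other blocks. Then $\pi_IW_a,\pi_IW_b$ is the basis dual to $Z_a,Z_b$ in the plane $\fa_I$. So (\ref{schur}) gives $A_{ab}\le0$, which proves iii).

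Finally, $R=\lambda-|Z|^2$ and $\|Z\|^2=\lambda$. So (\ref{limit-norm}) gives $\lim R(\Phi_\tau p)=\|\pi_IZ\|^2$. Since $\fa_I$ is spanned by the $Z_a$ with $a\in J$, this is iv).
\end{proof}

\section{Proof of Theorem \ref{thm-cone}}

We keep the basis $W_a$ dual to $Z_a$. By Lemma \ref{lem-psh}, $\nabla W_a\ge0$. Also $Z=\sum\ell_aW_a$. For $c\in\mathbb R^k$ put $W_c=\sum c_aW_a$, and let $\Psi_c$ be the time-one flow of $\re W_c$. These maps commute, $\Psi_{\tau\ell}=\Phi_\tau$, and $\Psi_c^*g\ge g$ whenever all $c_a\ge0$. Write $|\cdot|_P$ for the norm defining the metric of $P$.

\begin{proof}[Proof of Theorem \ref{thm-cone}]
We have $\mu_a=Z_a\phi$. The restriction of $\phi$ to an orbit of $\re Z_a$ is convex, and it is bounded in the backward direction. So $\mu_a\ge0$. The Gram matrix $g(Z_a,\bar Z_b)$ is at most $A$ everywhere. Hence $\mu$ is $1$-Lipschitz, and
\begin{equation}\label{segment}
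d(\Psi_cx,\Psi_{c'}x)\le|c-c'|_P .
\end{equation}

Consider the compact set
\[
S=\Big\{\sum_{i\in I_a}|z_i|^2=1\ \text{for all }a\Big\}.
\]
By (\ref{limit-norm}) and Dini's theorem, $g_\tau(Z_a,\bar Z_b)\to A_{ab}$ and $R_\tau\to0$ uniformly on $S$. Therefore $w_\tau=o(\tau^2)$ on $S$. By Lemma \ref{lem-scales} i), $S$ has $g_\tau$-diameter $o(\tau)$.

Fix a small $\epsilon>0$, and let
\[
Q_r=\{c:\ \epsilon r\ell_a\le c_a\le\epsilon^{-1}r\ell_a\ \text{for all }a\}.
\]
For $c\in Q_r$ we have $g_{\epsilon r}\le\Psi_c^*g\le g_{r/\epsilon}$. Differentiate $\mu$ along $s\mapsto\Psi_{sc}x$, and use these inequalities for $sc$ in place of $c$. We obtain, uniformly for $c\in Q_r$ and $x\in S$,
\begin{equation}\label{interior}
\mu(\Psi_cx)=c+o(r),\qquad \operatorname{diam}\Psi_c(S)=o(r).
\end{equation}

Let $y$ be any point with $m=\mu(y)\in Q_r$. No block of $y$ vanishes, so $y=\Psi_cx$ for some $c\in\mathbb R^k$ and $x\in S$. We claim that $c=m+o(r)$. The map $F(c)=\mu(\Psi_cx)$ is monotone, since
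\[
\sum_{a,b}A^{ab}\big(F_a(c)-F_a(c')\big)(c_b-c'_b)
\]
is an integral of $|W_{c-c'}|^2$. Suppose that $|c-m|_P>\delta r$ for a small fixed $\delta>0$. Let $c'$ be the point of the segment from $m$ to $c$ at distance $\delta r$ from $m$. By (\ref{interior}), applied with $\epsilon/2$,
\[
F(c)-F(c')=m-c'+o(r).
\]
For large $r$ this has negative inner product with $c-c'$, a contradiction. The claim is proved. Together with (\ref{segment}) and (\ref{interior}), it gives
\begin{equation}\label{distance}
d(y,y')\le|\mu(y)-\mu(y')|_P+o(r)\quad\text{if }\mu(y),\mu(y')\in Q_r .
\end{equation}

Now let $y\in B(o,r)$ be arbitrary, and put $\tau=2\epsilon r$. The function $\mu_a\circ\Phi_\tau-\ell_a\tau$ is caloric with bounded gradient. So under $\nu_{y;\tau}$ it has mean $\mu_a(y)$ and variance $O(\tau)$. By Lemma \ref{lem-scales} i), $\int d_\tau(y,\cdot)\,d\nu_{y;\tau}\le C\tau$. Also $d(y,\Phi_\tau y)\le C\tau$. Chebyshev's inequality therefore gives a point $\hat y$ with
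\[
d(y,\hat y)\le C\epsilon r,\qquad \mu(\hat y)=\mu(y)+2\epsilon r\ell+O(\sqrt r)\in Q_r .
\]
Apply (\ref{distance}) to such points. Let $r\to\infty$ and then $\epsilon\to0$. This proves the distance estimate. By (\ref{interior}), the image of $\mu$ is $o(r)$-dense in the ball of radius $r$ of $P$. The Gromov-Hausdorff convergence follows.

The inner normals to the facets of $P$ have Gram matrix proportional to $A$. So the dihedral angles satisfy
\[
\cos\vartheta_{ab}=-A_{ab}/\sqrt{A_{aa}A_{bb}}\ge0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-main}]
i) The closure of the group generated by the $\im Z_a$ is an isometric torus. Its rank is $\sum_a\dim_{\mathbb Q}\operatorname{span}_{\mathbb Q}\{h_i:i\in I_a\}$, which is at least $k$.

ii) If $k=1$, then $S$ is a sphere about $o$ and $R_\tau\to0$ uniformly on it. So $R\to0$ at infinity. If $k\ge2$, choose $p\ne o$ with a vanishing block. By Theorem \ref{thm-symmetry} iv), $R$ has a positive limit along $\Phi_\tau p$.

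iii) Suppose that $A_{ab}=0$ for all $a\in J$ and $b\notin J$, where $J$ is a proper nonempty subset of $\{1,\dots,k\}$. Then
\[
W=\sum_{a\in J}Z_a=\sum_{a\in J}\ell_aW_a,
\]
so $\partial\bar\partial\theta_W\ge0$. At $o$ this tensor is nonzero and has a kernel. It solves the Lichnerowicz heat equation, whose reaction term is nonnegative by the curvature assumption. By Hamilton's strong maximum principle its kernel is parallel, and $M$ splits by de Rham's theorem. A product does not have positive bisectional curvature, which gives the last statement.
\end{proof}

\end{document}
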